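\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mg}{\mathfrak{m}}

\begin{document}

\title[A Converse to the Black Hole Topology Theorem]{A Converse to the Topology Theorem for Stationary Black Holes in Five Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that every closed orientable 3-manifold of positive Yamabe type is the event horizon cross-section of a smooth, static, asymptotically flat black hole which obeys the dominant and strong energy conditions. The spacetimes are vacuum near the horizon and Schwarzschild near infinity. Together with the theorem of Galloway and Schoen, this determines all horizon topologies of 5-dimensional stationary asymptotically flat black holes under the dominant energy condition. In particular, all spherical space forms and all of their connected sums occur. The main tool is a surgery theorem for static spacetimes that preserves the energy conditions and may be applied across the horizon. In higher dimensions it realizes every finitely presented fundamental group, and it classifies the simply connected horizons of dimension $n\geq5$ when $n\not\equiv1,2 \pmod 8$.
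\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Which closed manifolds can be the horizon of a black hole in equilibrium? Two general restrictions are known for stationary, asymptotically flat spacetimes that obey the dominant energy condition. The first is the black hole topology theorem, due to Hawking \cite{Hawking} in four dimensions and to Galloway and Schoen \cite{GS,Galloway} in general. It states that each component of a horizon cross-section is of positive Yamabe type, that is, it admits a metric of positive scalar curvature. The second is topological censorship \cite{FSW,CW}. It makes the domain of outer communication simply connected, so that the cross-section bounds a compact oriented manifold. In spacetime dimension 4 only spheres remain. In dimension 5, the classification of 3-manifolds of positive scalar curvature shows that each component has the form
\begin{equation}\label{list}
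S^3/\Gamma_1\,\#\cdots\#\,S^3/\Gamma_k\,\#\,l(S^1\times S^2),
\end{equation}
where the $\Gamma_i\subset SO(4)$ are finite groups acting freely; see \cite{Survey}.

It has not been known whether this list is sharp. Besides the sphere, the asymptotically flat examples have been the ring $S^1\times S^2$ of Emparan and Reall \cite{ER}, and the lens spaces $L(p,1)$ of minimal supergravity \cite{KL,TN}. Khuri and Rainone \cite{KR} obtained all lens spaces using Kaluza-Klein matter, with a weaker, formal notion of asymptotic flatness, and they recorded the realization of the full list as an open problem. For connected sums the evidence has pointed the other way. Khuri, Woolgar, and Wylie \cite{KWW} excluded them for extreme vacuum horizons, apart from $\mathbb{RP}^3\#\mathbb{RP}^3$. Galloway, Khuri, and Woolgar \cite{GKW} extended this to vacuum horizons of controlled geometry and low temperature, and noted that no example with a connected sum horizon was known. We will show that the whole list is realized.

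Consider an $(n+2)$-dimensional static spacetime
\begin{equation}\label{static}
\mathbf{g}=-N^2dt^2+g,\qquad \Ric(\mathbf g)-\tfrac12R(\mathbf g)\mathbf g=T,\qquad n\geq 3.
\end{equation}
It will be called a \emph{static black hole with horizon $\cH$} if the following holds. The metric $g$ and lapse $N>0$ are smooth on the interior of a connected manifold $M^{n+1}$, which is the union of a compact set and one asymptotically flat end. Furthermore $\partial M=\cH$, and $\mathbf g$ extends smoothly across a bifurcate Killing horizon with bifurcation surface $\cH$. The metric $N^{-2}g$ is then complete, so \eqref{static} is a globally hyperbolic domain of outer communication, and $\cH$ is a cross-section of its event horizon.

\begin{theorem}\label{main}
Let $\cH$ be a closed orientable 3-manifold, not necessarily connected, of positive Yamabe type. Then there is a static black hole with horizon $\cH$ having the following properties.
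\begin{itemize}
\item[(i)] The dominant and strong energy conditions hold everywhere.
\item[(ii)] The spacetime is vacuum in a neighborhood of the horizon.
\item[(iii)] Outside a compact subset of $M$ it is a Schwarzschild-Tangherlini spacetime of positive mass.
\end{itemize}
\end{theorem}

Under the standard regularity hypotheses of the two restrictions recalled above, we obtain a classification.

\begin{corollary}
A closed 3-manifold is the horizon cross-section of a stationary asymptotically flat black hole obeying the dominant energy condition if and only if each of its components has the form \eqref{list}.
\end{corollary}

Some matter is unavoidable in Theorem \ref{main}. Indeed, Hollands, Holland, and Ishibashi \cite{HHI} proved that for analytic nondegenerate vacuum black holes, a horizon which is not prime is a sum of lens spaces and copies of $S^1\times S^2$. On the other hand, by (ii) our horizons satisfy the vacuum horizon equation, which is the only part of the field equations used in \cite{GKW}. Thus the low temperature hypothesis of that work cannot be removed by an argument that uses only the vacuum equations near the horizon, the energy conditions, and asymptotic flatness.

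\begin{remark}
The class of spacetimes considered here is that of the topology theorem, namely the matter is restricted by energy conditions and not by a field theory chosen in advance. Each example does solve the Einstein equations coupled to an elastic medium whose Lagrangian obeys the dominant energy condition identically, but the constitutive law depends on the example; see Remark \ref{lagrangian}. We do not decide whether connected sums occur in pure vacuum.
\end{remark}

The method also applies in higher dimensions.

\begin{theorem}\label{higher}
There is a static black hole with connected horizon $\cH^n$, having properties $(\mathrm{i})$--$(\mathrm{iii})$ of Theorem \ref{main}, in each of the following cases.
\begin{itemize}
\item[(a)] $n\geq5$, and $\cH$ is any closed simply connected manifold that bounds a compact oriented manifold. If $\cH$ is spin and $n\equiv1,2\pmod 8$, we require that it bound a spin manifold.
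\item[(b)] $n\geq5$, and $\cH$ is any homotopy sphere of positive Yamabe type.
\item[(c)] $n=4$, and $\cH$ is homeomorphic to any prescribed closed, smooth, simply connected 4-manifold of signature zero.
\item[(d)] $n\geq4$, and $\pi_1(\cH)$ is any prescribed finitely presented group.
\end{itemize}
\end{theorem}

The oriented bounding condition in (a), the Yamabe condition in (b), and the signature condition in (c) are all necessary. We do not know whether the spin requirement in (a) can be weakened to positive Yamabe type.

For apparent horizons in initial data sets, many topologies were constructed by Dahl and Larsson \cite{DL}. In that problem the energy condition is the single inequality $R(g)\geq0$. Equilibrium is much more restrictive. With $X=-d\log N$, the energy conditions for \eqref{static} bound the full Bakry-\'Emery tensor
\begin{equation}
\Ric_X^1(g)=\Ric(g)+\tfrac12\mathcal L_Xg-X\otimes X=\Ric(g)-N^{-1}\hess N
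\end{equation}
from both sides, and the lower bound is always saturated at the horizon. Nevertheless, in Theorem \ref{surgery} we prove an analogue of the surgery theorem of Gromov-Lawson \cite{GL} and Schoen-Yau \cite{SY}. As in their construction, a thin sphere supplies positive energy density. The lower bound in the remaining directions is produced by making the lapse decrease toward the surgery locus faster than lengths along that locus do. Surgery for the different condition of positive Bakry-\'Emery curvature has been studied by Reiser and Tripaldi \cite{RT}. Since nontrivial spherical space forms cannot be reached from $S^3$ by surgery in codimension three, they require a second construction, which is based on quotients of Gibbons-Hawking spaces.

The paper is arranged in the following way. Section \ref{sec2} formulates a strict version of the energy conditions that makes sense at the horizon, and gives a gluing lemma. The surgery theorem is proved in Section \ref{sec3}, and spherical space forms are treated in Section \ref{sec4}. In Section \ref{sec5} the matter is removed near the horizon and near infinity. Theorems \ref{main} and \ref{higher} are proved in Section \ref{sec6}. The appendix contains a local existence result for the static vacuum equations.

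\section{Energy Conditions for Static Metrics}\label{sec2}

\subsection{Admissible metrics}
The Ricci tensor of \eqref{static} is $\sigma N^2dt^2+B$, where
\begin{equation}
\sigma=N^{-1}\Delta N,\qquad B=\Ric(g)-N^{-1}\hess N.
\end{equation}
Hence $T=\rho N^2dt^2+P$, with energy density $\rho$ and stress $P$ given by
\begin{equation}\label{SZ}
2\rho=\tr B+\sigma,\qquad S:=\rho g+P=B+\sigma g,\qquad Z:=\rho g-P=(\tr B)g-B.
\end{equation}
The dominant and strong energy conditions together are equivalent to $\sigma\geq0$, $S\geq0$, and $Z\geq0$. Note that $Z>0$ means that any $n$ of the $n+1$ eigenvalues of $B$ have positive sum.

To treat the horizon we pass to Riemannian signature. Let $x$ be a smooth function on $M$ which is positive in the interior, with $x=0$ and $dx\neq0$ on $\partial M$, and set
\[
\hat M=\{(y,\xi)\in M\times\R^2\mid |\xi|^2=x(y)\}.
\]
This is a smooth manifold on which $O(2)$ acts with fixed set $\partial M$, and near that set it is $\partial M\times D^2$. Different choices of $x$ are related by rescaling $\xi$. Let $\tau$ be the polar angle of $\xi$. By Whitney's theorem on even functions, each smooth invariant symmetric 2-tensor on $\hat M$ is uniquely of the form
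\begin{equation}\label{decomp}
E=a|d\xi|^2+k,
\end{equation}
where $a$ is a smooth function and $k$ is a smooth symmetric tensor on $M$. They depend smoothly on any parameters, and are bounded in terms of $E$ and its first two $\xi$-derivatives.

An invariant Riemannian metric on $\hat M$ has the form $\hat g=N^2d\tau^2+g$, and $\Ric(\hat g)=B-\sigma N^2d\tau^2$. Observe that the smooth structure of $M$ is the one in which $N^2$ is a boundary defining function. Replacing $|d\xi|^2$ and $x$ in \eqref{decomp} by $d\xi_1^2-d\xi_2^2$ and $\xi_1^2-\xi_2^2$ extends the associated spacetime \eqref{static} across a bifurcate Killing horizon.

Given $\hat g$ and any invariant $E$, write $E=B_E-\sigma_EN^2d\tau^2$ and define $\rho_E$, $S_E$, $Z_E$ by \eqref{SZ}. The function $\sigma_E$ is smooth on $M$. So is the tensor $S_E=E+\sigma_E\hat g$, since its coefficient $a$ vanishes. The eigenvalues of $Z_E$ relative to $g$ are continuous up to $\partial M$, as is seen by restricting to $\{\xi_2=0\}$. Fix an auxiliary Riemannian metric on $M$, smooth up to the boundary, and define the \emph{margin}
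\[
\mg_{\hat g}(E)=\min\{\sigma_E,\ \lambda_{\min}(S_E),\ \lambda_{\min}(Z_E)\}.
\]
Here $S_E$ is measured against the auxiliary metric and $Z_E$ against $g$. We write $E\succ0$ if the margin is positive at all points, including those of $\partial M$. The metric $\hat g$ is \emph{admissible} if $\Ric(\hat g)\succ0$. In terms of the distance $s$ to the horizon, this requires $S(\partial_s,\partial_s)$ to vanish there to exactly second order.

The margin is positively homogeneous and superadditive in $E$. It is locally Lipschitz in $(\hat g,E)$, with respect to uniform norms of these tensors and their first two $\xi$-derivatives. It does not decrease when a nonnegative tensor annihilating $\partial_\tau$ is added to $E$. In particular, admissibility on a compact set is open in the $C^4$ topology. It is invariant under scaling of $\hat g$, and away from the horizon $N$ and $g$ may be scaled separately.

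\subsection{A conformal criterion}
The next lemma uses the ansatz of the Majumdar-Papapetrou solutions \cite{Myers}, with a curved base.

\begin{lemma}\label{MP}
Let $\gamma$ be a Riemannian metric in dimension $n+1$, let $H>0$, and put $\omega=-H^{-1}\Delta_\gamma H$. If
\begin{equation}\label{good}
\omega>0,\qquad \Ric(\gamma)+\frac{\omega}{n-1}\gamma>0,
\end{equation}
then $g=H^{2/(n-1)}\gamma$ and $N=H^{-1}$ define an admissible metric.
\end{lemma}

\begin{proof}
With $U=\log N$ and norms taken in $\gamma$, the conformal change formulas give
\[
\sigma g=(\omega+|dU|^2)\gamma,\qquad
B=\Big(\Ric(\gamma)+\frac{\omega}{n-1}\gamma\Big)+\frac{|dU|^2\gamma-n\,dU\otimes dU}{n-1}.
\]
The last tensor has the eigenvalue $-|dU|^2$ once and $|dU|^2/(n-1)$ with multiplicity $n$. Each is at least $-|dU|^2$, and any $n$ of them have nonnegative sum. Thus $\sigma$, $S$, and $Z$ are positive.
\end{proof}

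A pair $(\gamma,H)$ satisfying \eqref{good} will be called \emph{good}. The basic example, referred to as the \emph{standard pair}, is a flat cone with radial coordinate $r$, and $H$ a positive multiple of $r^{-1/2}$. It has $\omega=\frac14(2n-3)r^{-2}$.

\subsection{Gluing}
The following smoothing of a thin shell is modeled on Perelman's gluing lemma for positive Ricci curvature \cite{Perelman}.

\begin{lemma}\label{glue}
Suppose that two invariant metrics, admissible up to a common closed invariant boundary hypersurface, induce the same metric there. Write them in Gaussian coordinates as $dr^2+G_r$ for $\pm r\geq0$, and let $K^\pm=\frac12\partial_rG|_{r=0^\pm}$ and $[K]=K^+-K^-$. Assume that either $[K]=0$, or
\begin{equation}
J:=-[K]-(\tr[K])\,dr^2\succ0.
\end{equation}
Then the union has a smooth admissible metric, which agrees with the given ones outside an arbitrarily small neighborhood of the hypersurface.
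\end{lemma}

\begin{proof}
The Ricci tensor is $-\frac12G''-\frac12(\tr G'')dr^2$, plus terms with at most one $r$-derivative. All estimates below hold together with derivatives tangent to the hypersurface, and hence they control the margin.

If $[K]=0$, mollify $G$ in $r$ at scale $\epsilon$, and interpolate back to $G$ with a fixed cut-off equal to one near $r=0$. Then $G$ and $G'$ change by $o(1)$. Up to an error $o(1)$, the new second derivative equals $G''$ for $|r|\geq\epsilon$, and is a convex combination of $G''(0^+)$ and $G''(0^-)$ for $|r|\leq\epsilon$. Superadditivity of the margin gives admissibility for small $\epsilon$.

If $J\succ0$, add $(2\epsilon)^{-1}(\epsilon-|r|)^2[K]$ to $G$ for $|r|\leq\epsilon$. The result is $C^1$ and piecewise smooth, with Ricci tensor $(2\epsilon)^{-1}J+O(1)$ on the two modified pieces. These are admissible for small $\epsilon$, and the first case applies at $r=0,\pm\epsilon$.
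\end{proof}

\section{A Surgery Theorem}\label{sec3}

Let $Y^p\subset M$ be a submanifold with framed normal bundle, and assume that $q=n-p\geq2$. We consider two cases.
\begin{itemize}
\item[(a)] $Y$ is a disk, $p\geq0$, meeting $\partial M$ transversely and exactly in $\partial Y$. Its preimage in $\hat M$ is $\hat Y=S^{p+1}$, which bounds $\hat W=D^{p+2}\subset\R^p\times\R^2$.
\item[(b)] $Y$ is a sphere, $p\geq1$, in the interior of $M$. Its preimage is $\hat Y=S^1\times S^p$, which bounds $\hat W=S^1\times D^{p+1}$.
\end{itemize}
Equivariantly replacing $\hat Y\times D^{q+1}$ by $\hat W\times S^q$ produces a manifold $\hat M'$ with quotient $M'$. In case (b), $M'$ is the result of ordinary surgery on $Y$. In case (a) with $p\geq1$, the horizon $\partial M'$ is obtained from $\partial M$ by surgery on the framed sphere $\partial Y$. When $p=0$ a new horizon component $S^n$ is created.

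\begin{theorem}\label{surgery}
If $\hat g$ is admissible, then $\hat M'$ has an admissible metric which agrees with $\hat g$ outside any prescribed neighborhood of $\hat Y$. When $p=0$, the same holds if $Y$ is an isolated orbifold point modeled on $\R^{n+1}/\Gamma$, and the new horizon component is then $S^n/\Gamma$.
\end{theorem}

The new metric will consist of a neck and a cap. Both are modeled on $dr^2+h_r+f(r)^2g_{S^q}$, where $h_r$ is a family of invariant metrics on $\hat Y$. Symmetric tensors are identified with endomorphisms. With $K=\frac12h^{-1}h'$, $\mu=f'/f$, and $\theta=\tr K+q\mu$, the nonzero Ricci components are
\begin{equation}\label{ric}
\begin{aligned}
\Ric(\partial_r,\partial_r)&=-\tr K'-\tr K^2-q(\mu'+\mu^2),\\
\Ric|_{\hat Y}&=\Ric(h_r)-K'-\theta K,\\
\Ric|_{S^q}&=\big((q-1)f^{-2}-\mu'-\theta\mu\big)\Pi,\\
\Ric(\partial_r,\cdot)|_{\hat Y}&=\dv K-d\tr K,
\end{aligned}
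\end{equation}
where $\Pi=f^2g_{S^q}$. Since $q\geq2$, any $n$ eigenvalues of $B$ include one from the factor $S^q$. Thus $Z>0$ whenever this eigenvalue is large compared with the negative parts of the others.

\subsection{The neck}
Call a metric on $\hat Y$ \emph{round} if it is a multiple of $g_{S^{p+1}}$ in case (a), or the product of a circle and a round $S^p$ in case (b). We allow pullback by a diffeomorphism equivariantly isotopic to the identity, as this does not affect the surgery.

\begin{lemma}\label{path}
Any invariant metric $h_0$ on $\hat Y$ is joined to a round metric $h_1$ by a smooth path $h_\chi$, $\chi\in[0,1]$, of invariant metrics such that
\begin{equation}\label{Q}
Q:=-\tfrac12\partial_\chi h_\chi=b\,h_\chi-\bar k_\chi\geq(q+1)h_\chi.
\end{equation}
Here $b>0$ is a constant, and $\bar k_\chi$ is a tensor on $Y$ which is positive definite up to $\partial Y$.
\end{lemma}

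\begin{proof}
Write $h_0=a_0(|d\xi|^2+k_0)$. We claim that there is a round metric $h_1=a_1(|d\xi|^2+k_1)$ with $k_1>k_0$ on $Y$. This is clear in case (b), where we may take $x=1$ on $Y$, and it is vacuous when $p=0$. Otherwise let $Y$ be the unit disk, with $x=1-|y|^2$. For a metric $a(|d\xi|^2+k)$ the associated optical metric $N^{-2}g$ is $x^{-1}(dx^2/4x+k)$. The unit sphere has $k=|dy|^2$, and with $|y|=\tanh s$ its optical metric is $ds^2+\sinh^2s\,g_{S^{p-1}}$. For $\Lambda\geq0$ the map $s\mapsto s+\Lambda\tanh s$, that is
\[
|y|\mapsto\frac{|y|+\tanh(\Lambda|y|)}{1+|y|\tanh(\Lambda|y|)},
\]
is a diffeomorphism of the closed disk and therefore lifts to $\hat Y$. Pulling back by it increases the optical metric by at least
\[
2\Lambda x\,ds^2+2\Lambda\sinh^2s\,g_{S^{p-1}}=2\Lambda x^{-1}|dy|^2.
\]
Thus $k_1\geq(1+2\Lambda)|dy|^2$, and the claim follows for large $\Lambda$.

Now let $a_\chi=a_0^{1-\chi}a_1^\chi$ and $h_\chi=a_\chi\big(|d\xi|^2+(1-\chi)k_0+\chi k_1\big)$. This gives $Q=b\,h_\chi-\bar k_\chi$ with $\bar k_\chi=\frac12a_\chi(k_1-k_0)$ and $b=\frac12\log(a_0/a_1)$. Scaling $h_1$ down makes $b$ as large as we please, while $\bar k_\chi$ is unchanged relative to $h_\chi$. This yields \eqref{Q}, where $b$ is constant in $\chi$ and is a smooth positive function of the point of $Y$.
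\end{proof}

Use the framing and the normal exponential map to identify a neighborhood of $\hat Y$ equivariantly with $\hat Y\times\{z\in\R^{q+1}\mid |z|\leq r_0\}$, and put $r=|z|$. Then $\hat g=h_0+|dz|^2+\mathcal E$, where $\mathcal E$ is smooth and vanishes at $z=0$. Fix a path $h_\chi$ as in Lemma \ref{path}.

\begin{lemma}\label{neck}
Let $\alpha>0$ be sufficiently small. For all small $\epsilon>0$ there is an admissible metric on $\hat M\setminus\{r<\epsilon\}$, equal to $\hat g$ outside $\{r<r_0\}$, for which $\{r=\epsilon\}$ has induced metric $h_1+(\epsilon/e)^2g_{S^q}$ and second fundamental form
\begin{equation}\label{Kplus}
K^+=\epsilon^{-1}\big(\alpha Q+(1+\alpha)\Pi+O(\epsilon)\big).
\end{equation}
\end{lemma}

\begin{proof}
Set $\chi=(\epsilon/r)^\alpha$ and $f=re^{-\chi}$, and define
\[
g_\chi=dr^2+h_\chi+f^2g_{S^q},\qquad \tilde g=g_\chi+(1-\chi)\mathcal E.
\]
Tensor components will be taken in coordinates on $\hat Y$ and the Cartesian coordinates $z$. We regard them as functions on $\hat Y$ depending on the independent parameters $(r,z/r,\chi,\alpha)\in[0,r_0]\times S^q\times[0,1]^2$. The symbol $O(u)$ denotes $u$ times a smooth family of this kind. By \eqref{decomp}, such a term changes margins by at most $C|u|$.

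The components of $g_\chi$ and $\tilde g$ are smooth families, and they agree at $r=0$. The operators $r\partial_{z^i}$ act as smooth vector fields in the parameters, and are tangent to both $\{r=0\}$ and $\{\chi=0\}$, because $r\,d\chi/dr=-\alpha\chi$. It follows that
\[
r^2\big(\Ric(\tilde g)-\Ric(g_\chi)-\Ric(\hat g)+\Ric(h_0)\big)
\]
is a smooth family which vanishes on both of these sets. It is therefore $O(r\chi)$. For $g_\chi$ we have $rK=\alpha\chi Q$ and $r\mu=1+\alpha\chi$. Inserting this in \eqref{ric} produces
\begin{equation}\label{neckric}
\Ric(\tilde g)=\Ric(\hat g)+\frac{\alpha\chi}{r^2}\Big(E_0+\Theta\Pi+O(\alpha)+O(r/\alpha)\Big),
\end{equation}
where
\[
E_0=(\tr Q-q)dr^2-(q-1)Q,\qquad \Theta=(q-1)\frac{e^{2\chi}-1}{\alpha\chi}+O(1)\geq\frac2\alpha-C.
\]

Relative to $g_\chi$ we have $\sigma_{E_0}=(q-1)b>0$. The tensor $S_{E_0}$ equals $(q-1)\bar k_\chi$ along $Y$, and it is positive in the $z$-directions because $\tr Q>q$. Hence for a large fixed $\Theta_0$, the margin of $E_0+\Theta_0\Pi$ is at least some $3c_0>0$, uniformly in the parameters. This persists for all $\Theta\geq\Theta_0$. Choose $\alpha$ small, and then shrink $r_0$ so that $r_0/\alpha$ is small. Since $\tilde g=g_\chi+O(r)$, the bracket in \eqref{neckric} has margin at least $c_0$ relative to $\tilde g$. Since also $\tilde g=\hat g+O(\chi)$, we find
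\[
\mg_{\tilde g}(\Ric(\tilde g))\geq\mg_{\hat g}(\Ric(\hat g))-C\chi+c_0\alpha\chi r^{-2}>0\qquad\text{for }\epsilon\leq r\leq r_0.
\]
Finally, cut off $\chi$ to zero on $r_0/2\leq r\leq r_0$. On this region the metric converges smoothly to $\hat g$ as $\epsilon\to0$, so it remains admissible. At $r=\epsilon$ we have $\chi=1$. There $\tilde g=g_\chi$ and their first derivatives differ by $O(1)$, which gives \eqref{Kplus}.
\end{proof}

\subsection{The cap}

\begin{lemma}\label{cap}
Let $h_1$ be round and let $\nu>0$ be sufficiently small. For all large $L$ there are an invariant metric $g_c$ and an invariant function $w$ on $\hat W\times S^q$, both $C^1$ and smooth on each side of one interior hypersurface, with the following properties.
\begin{itemize}
\item[(i)] The boundary metric is $L^2h_1+g_{S^q}$.
\item[(ii)] The outward shape operator is $\frac12$ on $S^q$. On $\hat Y$ it is $\nu'$ times the identity in case $(\mathrm a)$, and $\nu'$ times the projection to the circle in case $(\mathrm b)$, for a constant $0<\nu'\leq2\nu$.
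\item[(iii)] For all small $t>0$, the metric $e^{-2tw}g_c$ is admissible on both pieces.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a) take $h_r=\psi^2g_{S^m}$ with $m=p+1$. In case (b) take $h_r=\psi^2d\tau^2+\phi^2g_{S^p}$ and put $m=1$. Let $\beta=\psi'/\psi$. In case (a), and in case (b) wherever $\phi$ is constant, \eqref{ric} gives
\begin{equation}\label{capeq}
\begin{aligned}
\sigma&=\beta'+q\mu\beta+m\beta^2-(m-1)\psi^{-2},\\
S_{rr}&=-(m-1)(\beta'+\psi^{-2})+q(\mu\beta-\mu'-\mu^2).
\end{aligned}
\end{equation}
Moreover $S$ vanishes on the factor $S^m$, and in case (b) it is at least $\sigma$ on $S^p$.

\emph{The outer piece.} Let $\phi$ be constant and
\[
f=cr^{1+\nu},\qquad\psi=Ar^{2\nu}e^{-2/r},\qquad 1\leq r\leq r_1,
\]
where $r_1$ is defined by $f'(r_1)=\frac12$. Note that $r_1\to\infty$ as $c\to0$. The constants are chosen in the order $\nu$, $c$, $A$. We have $\mu=(1+\nu)/r$ and $\beta=2\nu/r+2/r^2$, and so
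\[
\beta'+q\mu\beta>0,\qquad \mu\beta-\mu'-\mu^2=\mu(\beta-\nu/r)>0.
\]
For large $A$ it holds that $\psi^{-2}\leq\min(\beta^2,-\beta')$, and thus $\sigma>0$ and $S_{rr}>0$. The Ricci eigenvalue on $S^q$ is
\[
(q-1)(1-f'^2)f^{-2}-f''/f-m\beta\mu.
\]
Its first term is at least $\frac34f^{-2}\geq3r^{-2}$. Apart from the nonnegative curvature of $S^p$ in case (b), all other contributions to the Ricci eigenvalues are bounded by $C(n)(\nu+r^{-1})r^{-2}$. If $\nu$ is small, the first term therefore dominates for $r\geq r_*(n)$. It dominates on $[1,r_*]$ if $c$ is small. Hence $Z>0$ and $S|_{S^q}>0$. At $r=1$ we have $\beta=\beta_1:=2+2\nu$ and $\mu=\beta_1/2$, while at $r=r_1$ we have $f\mu=\frac12$ and $f\beta\leq\nu+r_1^{-1}\leq2\nu$. After rescaling to make $f(r_1)=1$, properties (i) and (ii) are obtained by the choice of $A$ and $\phi$.

\emph{The core in case $(\mathrm a)$.} Use a radial coordinate $0\leq s\leq s_0$ and set
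\[
\psi=\frac{\sinh\lambda s}{\lambda},\qquad f=c\Big(\frac{\cosh\lambda s}{\cosh\lambda s_0}\Big)^j,\qquad\lambda^2=\beta_1^2-\psi_1^{-2},\qquad j=\frac{\beta_1^2}{2\lambda^2}.
\]
Here $\psi_1=Ae^{-2}$, and $s_0$ is determined by $\psi(s_0)=\psi_1$. This is a smooth warped product over a hyperbolic ball, and it matches the outer piece to first order. For large $A$ we have $\frac12<j<\frac34$, and \eqref{capeq} becomes
\[
\sigma=(m+qj)\lambda^2,\qquad S_{ss}=qj(1-j)\lambda^2\tanh^2\lambda s.
\]
All terms in the Ricci eigenvalues are bounded independently of $c$ and $A$, except for $(q-1)f^{-2}\geq c^{-2}$. So $Z>0$ and $S|_{S^q}>0$ for small $c$.

It remains to make $S$ strictly positive. Let $y_1,\dots,y_p$ be the invariant linear functions on $S^m\subset\R^p\times\R^2$, and put $v_i=\psi y_i$. Then $(\psi^2,v_1,\dots,v_p)$ are smooth coordinates on each piece of $\hat W/O(2)$, including at the center. We have shown that $S$ is a positive multiple of $d(\psi^2)^2$ plus a positive multiple of $\Pi$. Its kernel is the bundle spanned by the $\partial/\partial v_i$. Take $w=\sum v_i^2$. The restriction of $\hess v_i$ to the factor $S^m$ is a multiple of the metric. Consequently $S_{\hess w}=2\sum dv_i^2$ on the kernel of $S$, first away from the horizon and then everywhere by continuity. Terms proportional to the metric do not contribute to $S$, so under $g_c\mapsto e^{-2tw}g_c$ this tensor becomes
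\[
S+nt\,S_{\hess w}+nt^2dw^2.
\]
By compactness it is positive definite for small $t>0$, while $\sigma$ and $Z$ remain positive.

\emph{The core in case $(\mathrm b)$.} Here $w=0$. Choose a smooth, odd, nondecreasing function $\beta(s)$ with $\beta'(0)>0$, and with $\beta=\beta_1$ for $s\geq1$. Choose a smooth nondecreasing $\mu(s)$ which vanishes for $s\leq1$, equals $\beta_1/2$ for large $s$, and satisfies $\mu'\leq1/q$ on $[1,2]$ and $\mu'<\mu$ on $[2,\infty)$. Let $\phi$ be concave, equal to $s$ on $[0,2]$, and eventually equal to the required large constant. Take $s_0$ so large that all three functions are constant near $s_0$, and recover $\psi$ and $f$ from their required values there. With $\eta=\phi'/\phi\in[0,1/s]$, equations \eqref{ric} give
\begin{gather*}
\sigma=\beta'+\beta(\beta+p\eta+q\mu),\qquad S_{ss}\geq p\beta\eta+q(\mu\beta-\mu'-\mu^2),\\
S|_{S^p}\geq\beta'+\beta^2+q\mu(\beta-\eta).
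\end{gather*}
The first and third expressions are positive. For the second, use $\beta/s>0$ on $[0,1]$, then $p\beta\eta>1\geq q\mu'$ on $[1,2]$, and finally $\mu(\beta-\mu)\geq\mu>\mu'$ for $s\geq2$. The curvature of $ds^2+\phi^2g_{S^p}$ is nonnegative, and the remaining terms are again dominated by $(q-1)f^{-2}\geq c^{-2}$. Thus the core is admissible for small $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surgery}]
Take $L=e/\epsilon$, and attach the cap $L^{-2}g_c$ to the neck of Lemma \ref{neck}. The boundary metrics agree. With $c_\alpha=\frac12-\frac{1+\alpha}{e}$, the tensor $J$ of Lemma \ref{glue} satisfies
\[
\frac\epsilon eJ=-\frac\alpha eQ+c_\alpha\Pi+\Big(qc_\alpha-\frac\alpha e\tr Q\Big)dr^2+O(\nu)+O(\epsilon).
\]
For small $\alpha$ we have $c_\alpha>\frac1{10}$. The explicit part then has $\sigma=\alpha b/e>0$, and its tensor $S$ equals $\alpha\bar k_1/e>0$ along $Y$. The remaining inequalities hold because the terms containing $c_\alpha$ dominate. Fix such an $\alpha$, then take $\nu$ small, and then $\epsilon$ small. This gives $J\succ0$.

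Extend $w$ from the boundary of the cap to a smooth invariant function on the neck, supported in $\{r<r_0\}$, and multiply the whole metric by $e^{-2tw}$. For small $t>0$ every piece is admissible and $J\succ0$ persists, while $[K]=0$ at the hypersurface inside the cap. Lemma \ref{glue} completes the construction. When $p=0$, each step is equivariant under any group of isometries fixing $Y$, which proves the orbifold statement.
\end{proof}

\section{Spherical Space Forms}\label{sec4}

In this section $n=3$. Let $\Sigma$ and $\Sigma'$ be spherical space forms. A \emph{block} from $\Sigma$ to $\Sigma'$ is a connected orientable 4-manifold with two ends, together with a good pair $(\gamma,H)$. On the inner end this is required to be the standard pair on the cone over $\Sigma$ for small $r$, and on the outer end the standard pair on the cone over $\Sigma'$ for large $r$. Condition \eqref{good} is invariant under separate scalings of $\gamma$ and $H$, so blocks may be composed.

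\begin{proposition}\label{blocks}
For every spherical space form $\Sigma$ there is a block from $\Sigma$ to $S^3$.
\end{proposition}

A related problem, in which a spherical space form is placed at the outer end of a 4-manifold of nonnegative Ricci curvature, was solved by Zhou \cite{Zhou}.

\subsection{Blocks from almost nonnegative Ricci curvature}
Let $\Ric_-\geq0$ denote the negative part of the least Ricci eigenvalue. Recall that a connected 4-orbifold which is the union of a compact set and a conical end satisfies a Sobolev inequality $\|u\|_{L^4}^2\leq C_S\|\nabla u\|^2_{L^2}$ for compactly supported $u$. The constant is uniform over uniformly equivalent metrics.

\begin{lemma}\label{criterion}
Let $(V,\gamma)$ be a connected orientable 4-orbifold with one singular point $o$, whose link is $\Sigma$. Suppose that outside a compact set $\gamma=dr^2+r^2h$, where $h$ is a metric with $\Ric(h)\geq2h$ on a closed connected 3-manifold $\Sigma'$. If $C_S\|\Ric_-\|_{L^2}<\frac14$, then there is a block from $\Sigma$ to a spherical space form diffeomorphic to $\Sigma'$.
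\end{lemma}

\begin{proof}
Cutting off in normal coordinates on a very small ball makes $\gamma$ flat near $o$. The curvature stays bounded in this process, so the hypothesis is preserved. Choose a smooth function $\eta\geq\Ric_-$, compactly supported in $V\setminus\{o\}$, with $C_S\|\eta\|_{L^2}<\frac14$. Then $\mathcal P=-\Delta-2\eta$ satisfies
\begin{equation}\label{coercive}
\int u\,\mathcal Pu\geq\frac12\int|\nabla u|^2.
\end{equation}
Let $H_0>0$ be smooth on $V\setminus\{o\}$, and equal to $r^{-1/2}$ near $o$ and near infinity. Choose $F\geq0$, smooth and compactly supported in $V\setminus\{o\}$, so that $\mathcal PH_0+F>0$. Solve $\mathcal Pv=F$ with zero Dirichlet data on an exhaustion of $V$. By \eqref{coercive} the solutions are nonnegative and bounded in $L^4$, and hence they are locally bounded. On the end they are harmonic, so the maximum principle bounds them by $Cr^{-2}$. A subsequence converges to a solution $v\geq0$ which is smooth at $o$ in the orbifold sense, and is $O(r^{-2})$ at infinity with the corresponding decay of derivatives.

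Now $\mathcal P(H_0+v)>0$. Cutting off $v$ on a dyadic annulus of radius $r$ creates an error $O(r^{-2})$ as $r\to0$, and $O(r^{-4})$ as $r\to\infty$. Both are dominated by $\mathcal PH_0=\frac34r^{-5/2}$. We obtain a function $H>0$, equal to $r^{-1/2}$ on both ends, with $\omega>2\eta$. Thus $(\gamma,H)$ is good.

It remains to make the outer end flat, which is done with a slowly varying cone as in \cite{CN}. By Hamilton's theorem \cite{Hamilton}, $h$ is joined to a metric of constant curvature 1 by a smooth path of metrics with positive Ricci curvature. By inserting rescalings we may arrange that the path $h_\varsigma$ satisfies $\Ric(h_\varsigma)\geq2h_\varsigma$, equals $h$ for $\varsigma\leq1$, and is constant for $\varsigma\geq2$. Replace the end by $dr^2+r^2h_{\delta\log r}$. This metric has $\Ric\geq-C\delta r^{-2}$, and $H=r^{-1/2}$ has $\omega=(\frac34+O(\delta))r^{-2}$. The pair is therefore good for small $\delta>0$.
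\end{proof}

\subsection{Lens spaces}

\begin{lemma}\label{lens}
If $1\leq b<a$ are coprime, then there is a block from $L(a,b)$ to a spherical space form with fundamental group $\Z_b$.
\end{lemma}

\begin{proof}
Let $U(1)$ act on the product $S^3\times S^2_+$ of a round sphere and hemisphere, with weights $(a,1)$ on $S^3\subset\C^2$ and by rotation with weight $b$ on $S^2_+$. The quotient $V_0$ has exactly one singular point, with link $L(a,b)$. Its boundary is totally geodesic and diffeomorphic to $S^3/\Z_b$. The horizontal spaces project onto $TS^2_+$, and onto subspaces of $TS^3$ of dimension at least two. Each nonzero horizontal vector therefore lies in a horizontal plane of positive curvature, and O'Neill's formula shows that $V_0$ has $\Ric>0$. The horizontal spaces of $S^3\times\partial S^2_+$ project injectively into $TS^3$, so the boundary metric $h$ has positive sectional curvature.

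A small conformal change, trivial on the boundary itself, makes the boundary strictly convex. Attach the end $ds^2+F(s)^2h$, $s\geq0$. Here $F(0)=1$, the derivative $F'>0$ is small, and $F$ is concave, with $F''(0)<0$ and $F$ eventually linear. This end has $\Ric\geq0$, with strict inequality at $s=0$. Perelman's lemma \cite{Perelman} states that two metrics of positive Ricci curvature, with isometric boundaries whose outward second fundamental forms have positive sum, may be smoothed near the seam keeping $\Ric>0$. The resulting orbifold has $\Ric\geq0$ and a conical end, and Lemma \ref{criterion} applies.
\end{proof}

\subsection{Noncyclic groups}
A spherical space form with noncyclic group is Seifert fibered with three exceptional fibers, at least one of which has order two. The next block removes that fiber.

\begin{lemma}\label{noncyclic}
If $\Gamma$ is not cyclic, then there is a block from $S^3/\Gamma$ to a spherical space form with cyclic fundamental group.
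\end{lemma}

\begin{proof}
\emph{Step 1: a Ricci flat orbifold.} After conjugation in $O(4)$ we may assume that $\Gamma\subset U(2)$, see \cite[Section 4]{Scott}. Let $\Z_\ell$ be its subgroup of scalars, and let $\bar\Gamma=\Gamma/\Z_\ell\subset SO(3)$. If $\bar\Gamma$ were cyclic then $\Gamma$ would be abelian, and hence cyclic since it acts freely. So $\bar\Gamma$ is dihedral or polyhedral, $S^2/\bar\Gamma$ has three cone points, and there is an orbit $\mathcal O\subset S^2$ whose stabilizers have order two. Consider the Gibbons-Hawking metric \cite{GH}
\[
\Psi^{-1}\vartheta^2+\Psi|dy|^2,\qquad\Psi=\frac{\ell}{2|y|}+\sum_{y_i\in\mathcal O}\frac1{2|y-y_i|},\qquad d\vartheta=*d\Psi,
\]
where $\vartheta$ is a connection on a circle bundle over $\R^3\setminus(\{0\}\cup\mathcal O)$. It is Ricci flat. Its completion has a smooth point over each $y_i$, and a point modeled on $\C^2/\Z_\ell$ over the origin. At these points the circle acts by scalars.

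The base is simply connected, so each element of $\bar\Gamma$ lifts to a bundle automorphism preserving $\vartheta$, uniquely up to the circle action. Taking the derivative at the central point identifies the group of all lifts with the preimage of $\bar\Gamma$ in $U(2)/\Z_\ell$. The subgroup $\Gamma/\Z_\ell$ thus acts isometrically. Let $(V,\gamma_0)$ be the quotient, whose central point $o$ has link $S^3/\Gamma$.

We next find the other singular points. A nontrivial element can only have fixed points over its axis in $\R^3$. Since it preserves $\vartheta$, it rotates the fibers by a constant angle over any segment of the axis that contains no pole of $\Psi$. On the segments adjacent to the origin this angle is nonzero, because $\Gamma$ acts freely on $S^3$. At the point over $y_i$, the stabilizer acts by a nonscalar involution in $U(2)$, and so it fixes a surface. This surface must lie over the ray $\{ty_i\mid t\geq1\}$. Hence the singular set of $V$ consists of $o$ and one properly embedded plane $\mathcal S$, along which the cone angle is $\pi$.

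At infinity $\Psi=\ell'/(2|y|)+O(|y|^{-2})$, where $\ell'=\ell+|\mathcal O|$. The corresponding difference of curvature forms has a $\bar\Gamma$-invariant primitive of size $O(|y|^{-2})$. It follows that $\gamma_0=dr^2+r^2h+O(r^{-2})$, with the corresponding decay of derivatives, where $h$ is a spherical orbifold metric that is singular along one Hopf circle. The underlying manifold $\Sigma'$ of the link is Seifert fibered over $S^2/\bar\Gamma$. The fiber over $\mathcal O$ is now ordinary, since the stabilizer acts trivially on it. Thus $\Sigma'$ is a union of two solid tori, and $\pi_1(\Sigma')$ is cyclic.

\emph{Step 2: the end.} Cut off the $O(r^{-2})$ term on $R\leq r\leq2R$. This introduces Ricci curvature with $L^2$ norm $O(R^{-2})$. For $r\geq2R$ replace the flat cone by $dr^2+F(r)^2h$, where $F$ is concave, $F=r$ near $2R$, and $F'=\frac12$ for $r\geq3R$. This part has $\Ric\geq0$. Call the resulting metric $\gamma_1$. Let $\lambda>0$ be constant inside $\{r=3R\}$, a function of $r$ outside, and equal to $F$ for $r\geq4R$. Then $\bar\gamma=\lambda^{-2}\gamma_1$ has a cylindrical end.

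\emph{Step 3: smoothing $\mathcal S$.} Work in the double cover of a tube about $\mathcal S$, and write $\bar\gamma=ds^2+\bar\gamma_s$, where $s$ is the distance to $\mathcal S$. Since $\mathcal S$ is totally geodesic, $\bar\gamma$ differs by $O(s^2)$ from its average under rotations of the normal bundle. By a cut-off at scale $\epsilon$, we may thus make $\bar\gamma$ rotationally invariant for $s\leq\epsilon$, keeping its curvature bounded independently of $\epsilon$. No change is needed where $\lambda$ is nonconstant. By the Jacobi equation, the shape operator of the tubes is $A=s^{-1}\Pi_1+O(s)$, where $\Pi_1$ is a projection of rank one. The Gauss equation then shows that $\Ric(\bar\gamma_s)$ is bounded.

Choose a smooth function $G(t)$ with $G=\frac12$ near $0$, $G=1$ for $t\geq1$, and $0\leq tG'\leq G/4$. Define
\[
\bar\gamma^\epsilon=G(s/\epsilon)^2ds^2+\bar\gamma_s,\qquad\gamma^\epsilon=\lambda^2\bar\gamma^\epsilon.
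\]
On $V$ these metrics are smooth across $\mathcal S$, with $s/2$ and twice the rotation angle as polar coordinates. The new shape operator is $A/G$. The Riccati, Gauss, and Codazzi equations give
\[
\Ric(\bar\gamma^\epsilon)=G^{-3}\partial_sG\,\big(A+(\tr A)G^2ds^2\big)+O(1).
\]
This is bounded below independently of $\epsilon$, because $0\leq s\,\partial_sG\leq\frac14$. The Hessian of $\lambda$ in the new metric is also bounded, since $\partial_s\lambda=O(s)$. Therefore, inside $\{r=5R\}$, the smoothing contributes a bounded amount to $\Ric_-$ on a set of volume $O(\epsilon^2)$.

For $r\geq5R$ we have $\gamma^\epsilon=dr^2+F^2h^\epsilon$. Here $h^\epsilon=h$ away from the singular circle, and near it
\[
h^\epsilon=G^2ds^2+\cos^2s\,d\varphi_1^2+\sin^2s\,d\varphi_2^2.
\]
The curvature operator of this metric has the eigenvalues
\[
G^{-2},\qquad G^{-2}(1+\cot s\,\partial_s\log G),\qquad G^{-2}(1-\tan s\,\partial_s\log G),
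\]
all of which exceed $\frac12$ for small $\epsilon$. So the end is a cone whose link $h^\epsilon/4$ has Ricci curvature at least $4$, and $\Ric_-=0$ there.

The metrics $\gamma^\epsilon$ are uniformly equivalent to $\gamma_0$, so their Sobolev constants are bounded independently of $R$ and $\epsilon$. Taking $R$ large and then $\epsilon$ small makes $\|\Ric_-\|_{L^2}$ arbitrarily small, and Lemma \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{blocks}]
Lemma \ref{noncyclic} reduces the problem to cyclic groups, and Lemma \ref{lens} allows an induction on the order of the group. For the trivial group, the standard pair on $\R^4\setminus\{0\}$ is a block.
\end{proof}

\section{Removing the Matter Near the Horizon and Near Infinity}\label{sec5}

\subsection{The horizon}
Let $s$ be the distance from $\cH=\partial M$. Near the horizon an invariant metric has the form
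\begin{equation}\label{normal}
\hat g=ds^2+s^2e^{2u}d\tau^2+g_s,
\end{equation}
where $u$ and $g_s$ are smooth and even in $s$, with $u=0$ and $g_s=h$ at $s=0$. With $A=\frac12g_s^{-1}g_s'$, and with $\top$ denoting the part tangent to $\cH$, we have
\begin{equation}\label{hor}
\begin{aligned}
\sigma&=u''+2u'/s+\tr A/s+u'^2+u'\tr A+\Delta u+|du|^2,\\
B_{ss}&=-u''-2u'/s-\tr A'-u'^2-\tr A^2,\\
B^\top&=-A'-A/s-(u'+\tr A)A+\Ric(g_s)-\hess u-du\otimes du,\\
B(\partial_s,\cdot)^\top&=\dv A-d\tr A-du'-(1/s+u')du+A\,du.
\end{aligned}
\end{equation}
The operators on the right-hand side are those of $g_s$.

\begin{lemma}\label{vachor}
An admissible metric may be modified near the horizon so that, for some $\epsilon>0$, it is analytic and Ricci flat for $s<\epsilon$, and admissible outside $\{s\leq\epsilon\}$.
\end{lemma}

\begin{proof}
After a small perturbation, $h$ is real analytic. Let $(u^0,g^0_s)$ be the Ricci flat metric with horizon metric $h$ that is provided by Lemma \ref{local}. The given metric is then $(u^0+s^2v,\,g^0_s+s^2k)$, with $v$ and $k$ smooth. We will interpolate by $(u^0+wv,\,g_s^0+wk)$, for a function $0\leq w(s)\leq s^2$.

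Put $j=(w/s^2,w'/s,w'')$, so that $j=0$ gives the vacuum metric and $j_1=(1,2,2)$ gives the admissible one. Use orthonormal frames obtained from one for $h$ by means of the square root of the metric. By \eqref{hor}, the Ricci tensor in such a frame is a smooth function
\[
\mathcal R(s,y,j)=\mathcal R(0,y,j)+sF(s,y,j),\qquad F(s,y,0)=0,
\]
and $\mathcal R(0,y,j)$ is linear in $j$. Writing $\zeta=w'/(2s)$ and $\varpi=w''-w'/s$, we find $\mathcal R(0,y,j)=\zeta\mathcal R(0,y,j_1)+\varpi J$, where
\[
\sigma_J=v,\qquad B_J=-\tfrac12k-(v+\tfrac12\tr k)ds^2
\]
are evaluated at $s=0$. For the admissible metric at $s=0$ we have $\sigma=6v+\tr k$, $B^\top=-2k$, and $\rho=-\tr k$. Consequently
\[
\sigma_J=\frac{\sigma+\rho}{6},\qquad\rho_J=\frac\rho2,\qquad S_J=\frac\rho2ds^2+\frac14S^\top+\frac{2\rho-\sigma}{12}h.
\]
Admissibility gives $0<S^\top<2\rho h$, and also $0<\sigma<2\rho$ because $n\tr B=\tr Z>0$. Thus $\sigma_J$, $S_J$, and $Z_J=\rho g-S_J$ are all strictly positive in an orthonormal frame.

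Now take $w(0)=0$ and $\zeta=\zeta(t)$, where $t=s/\epsilon$. We require that $\zeta=0$ for $t\leq1$ and $\zeta'>0$ for $t>1$, that $\zeta=e^{-1/(t-1)}$ just to the right of $1$, and that $\zeta=1-1/t$ for large $t$. Then $j$ is a bounded function of $t$ alone, and $\varpi=2t\zeta'(t)$. Near $t=1$ we have $|j|\leq C\varpi$, and for large $t$ we have $|j-j_1|\leq C/t\leq C\varpi$. Hence, uniformly in $\epsilon$,
\[
|F(s,y,j)-\zeta F(s,y,j_1)|\leq C\min(|j|,|j-j_1|)\leq C\varpi,
\]
and therefore
\[
\mathcal R(s,y,j)=\zeta\,\mathcal R(s,y,j_1)+\varpi\,(J+O(s)).
\]
The metric is thus admissible for $\epsilon<s\leq s_0$, where $s_0$ does not depend on $\epsilon$. On $[s_0/2,s_0]$ the function $w$ converges smoothly to $s^2$ as $\epsilon\to0$, so it may be joined to $s^2$ there.
\end{proof}

\subsection{The asymptotic end}

\begin{lemma}\label{vacinf}
Suppose that on the end of $M$ an admissible metric is given by the standard pair on $\R^{n+1}$. Then it may be modified on this end so that it is admissible inside some coordinate sphere, and is Schwarzschild-Tangherlini with positive mass outside.
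\end{lemma}

\begin{proof}
We attach an Einstein cluster \cite{Einstein}. For a function $m(\varrho)>0$ let
\[
g=\frac{d\varrho^2}{v^2}+\varrho^2g_{S^n},\qquad v^2=1-\frac{2m}{\varrho^{n-1}},\qquad\frac{\varrho N'}{N}=\beta:=\frac{(n-1)(1-v^2)}{2v^2}.
\]
The density is $\rho=nm'\varrho^{-n}$, the radial pressure vanishes, and the tangential pressure is $\beta\rho/n$. Moreover $n\sigma=(n-1+\beta)\rho$. The metric is therefore admissible where $m'>0$ and $\beta<n$, and it is Schwarzschild-Tangherlini where $m$ is constant. Start at the area radius $\varrho_0$ of a coordinate sphere in the given end, with $v=\frac23$ and thus $\beta=\frac58(n-1)$. Let $m'$ be small and positive on $[\varrho_0,2\varrho_0)$, and zero afterward. Then $\beta<n$ throughout. Normalize $N$ to be continuous at $\varrho_0$.

On the inner side, the shape operator of the junction has the eigenvalue $1/(2\varrho_0)$ in the $\tau$-direction, and $\big(1-\frac1{2(n-1)}\big)/\varrho_0$ on $S^n$. On the outer side the eigenvalues are $v\beta/\varrho_0$ and $v/\varrho_0$. With $\delta=\frac13-\frac1{2(n-1)}\geq\frac1{12}$, the tensor $\varrho_0J$ has
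\[
\sigma=(n-1)\big(\delta+\tfrac1{12}\big)\leq(2n-2)\delta,
\]
and its spatial eigenvalues are $n\delta-\sigma$ once and $\delta$ with multiplicity $n$. Hence $J\succ0$, and Lemma \ref{glue} applies.
\end{proof}

\section{Applications to the Topology of Horizons}\label{sec6}

Call a closed oriented $n$-manifold \emph{realizable} if it is the oriented boundary of a connected oriented manifold $M$ with one end, which carries an admissible metric given on that end by the standard pair on $\R^{n+1}$.

A realizable manifold is the horizon of a static black hole with properties (i)--(iii) of Theorem \ref{main}. Indeed, apply Lemmas \ref{vachor} and \ref{vacinf}, and rescale $t$ so that $N\to1$ at infinity. At each point the metric is then admissible or vacuum, so both energy conditions hold. Near the horizon it is analytic, and its continuation across the horizon is again vacuum.

\begin{proposition}\label{closed}
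The sphere $S^n$ is realizable, and realizability is preserved by oriented surgeries of codimension at least three.
\end{proposition}

\begin{proof}
On $\R^{n+1}$ the function $r^{-1/2}$ may be changed in any small ball about the origin into a smooth, positive, strictly superharmonic radial function $H$. It suffices to let $-r^nH'$ have positive derivative for $r>0$, and be a multiple of $r^{n+1}$ near $0$. Lemma \ref{MP}, followed by Theorem \ref{surgery} with $p=0$, then realizes $S^n$.

Next let $S^k\subset\cH=\partial M$ be a framed sphere with $k\leq n-3$. If $k=0$, join the two points by an arc in $M$. The framing extends over the arc because the surgery is oriented, and case (a) of Theorem \ref{surgery} applies. If $k\geq1$, push the sphere into a collar of the boundary, add the collar direction to its framing, and apply case (b). This inserts $D^{k+1}\times S^{n-k}$ into $M$. The cylinder traced out by the sphere in the collar ends on $S^k\times\{z_0\}$ for some $z_0\in S^{n-k}$, and it is closed off by $D^{k+1}\times\{z_0\}$. We obtain a disk bounded by the original sphere, over which the framing extends. Its dimension is $k+1\leq n-2$, so case (a) performs the desired surgery on $\cH$.
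\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{list}, $\cH$ is obtained from a disjoint union of oriented spherical space forms $\Sigma_1,\dots,\Sigma_k$ by oriented surgeries on 0-spheres. These have codimension three, so it is enough to realize the disjoint union.

Take distinct points $z_1,\dots,z_k\in\R^4$ and the strictly superharmonic function $H=\sum|z-z_i|^{-1/2}$. At a small distance $r$ from $z_i$, cut off the other summands. At a large radius $r$, cut off $H-k|z|^{-1/2}$. The errors in $\Delta H$ are $O(r^{-2})$ and $O(r^{-7/2})$ respectively, and both are dominated by the leading term of order $r^{-5/2}$. We thus have a good pair which is standard near each $z_i$ and near infinity. At $z_i$ insert a rescaled block from $\Sigma_i$ to $S^3$, as given by Proposition \ref{blocks}. If necessary, compose the attaching map with a reflection to obtain the required orientation of $\Sigma_i$. Complete each inner end with an orbifold point, and smooth $H$ there as in the previous proof. Lemma \ref{MP} gives an admissible metric, and Theorem \ref{surgery} replaces the orbifold points by horizons $\Sigma_i$.
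\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
By Proposition \ref{closed}, it suffices to obtain $\cH$ from $S^n$ by oriented surgeries of codimension at least three. Gromov and Lawson \cite[proofs of Theorems B and C]{GL} showed that this is possible for a closed simply connected manifold of dimension $n\geq5$ in two situations: when it is a spin boundary, and when it is a non-spin oriented boundary. By Anderson, Brown, and Peterson \cite{ABP}, the map $\Omega_n^{\mathrm{Spin}}\to\Omega_n^{SO}$ is injective unless $n\equiv1,2\pmod8$. This proves (a).

A homotopy sphere of positive Yamabe type has vanishing $\alpha$-invariant \cite{Hitchin}. Its other $KO$-characteristic numbers and its Stiefel-Whitney numbers vanish because it is stably parallelizable. It is therefore a spin boundary \cite{ABP}, and (b) follows from (a).

By the classification of indefinite unimodular forms and Freedman's theorem \cite{Freedman}, a manifold as in (c) is homeomorphic to $S^4$, or to a connected sum of copies of $S^2\times S^2$ or of $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. These arise from $S^4$ by surgery on circles. For (d), perform one surgery on a 0-sphere for each generator and one surgery on a circle for each relation. The codimension is at least $n-1\geq3$.
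\end{proof}

\begin{remark}\label{lagrangian}
The matter occupies an open set $\Omega$ with compact closure in the interior of $M$, on which $S$ and $Z$ are commuting positive definite endomorphisms. Define a Riemannian metric $k$ and a positive function $\mathcal V$ on $\Omega$ by $g^{-1}k=SZ^{-1}$ and $\mathcal V=\rho/\det(1+g^{-1}k)$. For maps $\Phi$ from spacetime into $\Omega$ consider the elastic, or Skyrme type, Lagrangian
\[
-\mathcal V(\Phi)\det(1+D),\qquad D=\mathbf g^{-1}\Phi^*k.
\]
The determinant is the sum of the elementary symmetric functions of $D$, and so the dominant energy condition holds for every $\Phi$, see \cite{Wong}. The stress-energy tensor is $\mathcal V\det(1+D)\big(2D(1+D)^{-1}-1\big)$. For the projection $\Phi:\R\times\Omega\to\Omega$ this equals $T$, by \eqref{SZ}. Since this map is a submersion, its Euler-Lagrange equations follow from $\dv T=0$. Thus each of our examples solves the coupled Einstein-matter equations of such a medium.
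\end{remark}

\appendix

\section{Static Vacuum Metrics Near a Horizon}\label{secA}

Local existence results of the following kind go back to Moncrief \cite{Moncrief}. We include a proof that covers all dimensions.

\begin{lemma}\label{local}
Let $h$ be an analytic metric on a closed manifold $\cH$. Then for small $s$ there is an analytic Ricci flat metric of the form \eqref{normal} with $g_0=h$.
\end{lemma}

\begin{proof}
Write $g_s=h+s^2G$, $u=s^2U$, and $D=s\partial_s$. By \eqref{hor}, the equations $B^\top=0$ and $\sigma=0$ take the form
\begin{equation}\label{fuchs}
\begin{aligned}
(D+2)^2G&=2\Ric(h)+s^2F_1,\\
(D+2)(D+3)U+\tfrac12\tr_h(D+2)G&=s^2F_2.
\end{aligned}
\end{equation}
The $F_i$ are analytic in $s^2$, $y\in\cH$, $G$, $U$, $DG$, and $DU$. They are affine in the first and second $y$-derivatives of $G$ and $U$, apart from terms quadratic in the first derivatives which carry a further factor $s^2$. There is a unique formal power series solution, and it is even in $s$. Let $X$ be the difference between $(G,U)$ and its value at $s=0$, and set $\mathbf v=(X,DX,s\partial_yX)$. In a local analytic orthonormal frame for $h$, system \eqref{fuchs} becomes
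\[
D\mathbf v+\mathsf A\mathbf v=s\,\mathbf f(s,y,\mathbf v,\partial_y\mathbf v),\qquad\mathbf v|_{s=0}=0,
\]
where $\mathbf f$ is analytic and $\mathsf A$ is a constant matrix with eigenvalues $0$, $2$, and $3$. Since $|(i+\mathsf A)^{-1}|\leq C/i$ for all integers $i\geq1$, the formal solution is majorized by the solution of a regular Cauchy-Kovalevskaya system $\partial_s\mathbf v=C\tilde{\mathbf f}$, in which $\tilde{\mathbf f}$ majorizes the components of $\mathbf f$. Hence the series converges. The local solutions agree on overlaps by uniqueness.

It remains to show that $\varphi=B_{ss}$ and $\eta=B(\partial_s,\cdot)^\top$ vanish. They are analytic up to $s=0$, and the contracted Bianchi identity reads
\[
\tfrac12\varphi'+\theta\varphi+e^{-u}\dv(e^u\eta)=0,\qquad\eta'+\theta\eta=\tfrac12d\varphi,
\]
where $\theta=s^{-1}+u'+\tr A$. If the coefficients of $s^l$ in $\varphi$ and $\eta$ vanish for $l<i$, then these equations give $(\frac i2+1)\varphi_i=0$ and $(i+1)\eta_i=0$. By induction $\varphi=\eta=0$.
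\end{proof}

\end{document}
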